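\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dt}{\frac{d}{dt}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp angle condition]{A sharp angle condition for the convergence of the mean curvature flow of almost calibrated surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
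\subjclass[2020]{Primary 53E10; Secondary 53D12, 30C62}
\keywords{Lagrangian mean curvature flow, symplectic surfaces, almost calibrated, Thomas-Yau conjecture}

\begin{abstract}
We prove that an immersed torus in a flat Calabi-Yau surface whose K\"ahler angle satisfies $\cos\alpha\ge 2\sqrt2/3$ flows by mean curvature, for all time and through embeddings, to a flat torus. In particular, the conclusion of the Thomas-Yau conjecture holds there for every Lagrangian torus whose phase oscillates by at most $2\arcsin(1/3)$. No graph, symmetry or curvature assumption is needed. The same constant governs the $C^0$-stability of special Lagrangian surfaces, and of holomorphic curves of any genus in any K\"ahler-Einstein surface. Among symplectic surfaces it is optimal in both results.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a Calabi-Yau manifold of complex dimension two, with K\"ahler form $\omega$ and holomorphic volume form $\Omega$. The phase $\theta$ of an oriented Lagrangian immersion $F:M\to N$ is defined by $F^*\Omega=e^{i\theta}d\mu$. The immersion is \emph{special Lagrangian} if $\theta$ is constant. It is \emph{almost calibrated} if $\cos\theta>0$, possibly after $\Omega$ has been multiplied by a constant of modulus one.

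The form $\kappa=\re\Omega$ is the K\"ahler form of a second complex structure on $N$. Every oriented surface, Lagrangian or not, has a \emph{K\"ahler angle} $\alpha$ with respect to it, given by
$$F^*\kappa=\cos\alpha\,d\mu.$$
On a Lagrangian $\cos\alpha=\cos\theta$, and the holomorphic curves of $\kappa$ are the special Lagrangians of phase zero. The definition of $\alpha$ makes sense in any K\"ahler-Einstein surface $(N,\kappa)$, and surfaces with $\cos\alpha>0$ are called \emph{symplectic}. This condition is preserved by the mean curvature flow
\begin{equation}\label{mcf}
\dt F=H,\qquad F(\cdot,0)=F_0,\tag{$\ast$}
\end{equation}
and it excludes singularities of type-I \cite{chenli,wang}.

Smoczyk \cite{smoczyk} showed that the number $\epsilon=\min\cos\alpha$ controls the volume of all measurable subsets of an almost calibrated Lagrangian under a reparametrization of \eqref{mcf}. His aim was to restrict the eternal solutions that can model a type-II singularity. The conjecture of Thomas and Yau \cite{thomasyau}, later reformulated by Joyce \cite{joyce}, asks for more. It predicts that a suitable condition on the range of $\theta$ prevents singularities altogether and forces convergence to a special Lagrangian.

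The convergence theorems known to us need hypotheses of another kind. They assume that the surface is a graph \cite{clt,smoczykwang,wang2}, or that its Gauss map satisfies a condition which in dimension two implies this \cite{leewang}, or that it has a circle symmetry \cite{lotayoliveira}, or that its curvature is pinched or small in some sense \cite{hanli,kt,li}. On the other hand, Neves \cite{neves} found singular flows in every Hamiltonian isotopy class. Sz\'ekelyhidi \cite{szekelyhidi} recently found neck pinches for which the oscillation of $\theta$ is arbitrarily small. So no bound on the angle can work for all surfaces. Our main result says that for tori in flat spaces such a bound does suffice, and determines the best one.

\begin{thma}
Let $N=\C^2/\Gamma$, where $\Gamma$ is a discrete group of translations, and let $F_0:M\to N$ be an immersed torus with
$$\epsilon:=\min_M\cos\alpha\ \ge\ \frac{2\sqrt2}{3}.$$
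Then the solution of \eqref{mcf} exists for all time, is an embedding for every $t>0$, and converges smoothly to a flat torus. If $\epsilon>2\sqrt2/3$, then $F_0$ is an embedding as well, and
\begin{equation}\label{eq curv}
|A|^2\le \frac{C(\epsilon)}{t}\qquad\text{for all }t>0.
\end{equation}
\end{thma}

\begin{remark}\mbox{}
\begin{enumerate}[(i)]
\item The theorem applies to every Lagrangian torus in a flat $T^4$ or in $T^*T^2$ with
$$\max\theta-\min\theta\le 2\arcsin\tfrac13\approx 38.9^\circ.$$
For $t>0$ the flow is then a Hamiltonian isotopy, and its limit is special Lagrangian. This is the behaviour predicted by Thomas and Yau.
\item The constant in \eqref{eq curv} depends on nothing but $\epsilon$. In particular it is independent of $\Gamma$ and of the area and curvature of $F_0$.
\end{enumerate}
\end{remark}

\begin{example}
A small angle does not make a torus graphical. Fix $\eta>0$ and finitely many oriented Lagrangian planes with $|\theta|<\eta$. Formula \eqref{eq trace} below, applied to a path of great circles, produces a Lagrangian disc with $|\theta|<\eta$ which is flat near its boundary and has all these planes among its tangent planes. Insert it into a flat special Lagrangian torus. If the chosen planes are sufficiently dense, no linear projection of the resulting surface to $\R^2$ is a local diffeomorphism.
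\end{example}

The mechanism behind Theorem A is local. In curved spaces, and for arbitrary genus, it gives the following stability theorem. The initial surface is only assumed to lie near $\Sigma$ as a set. It need not be a graph over $\Sigma$, and its area need not be close to that of $\Sigma$.

\begin{thmb}
Let $\Sigma$ be a closed, connected, smoothly embedded holomorphic curve in a K\"ahler-Einstein surface $(N,\kappa)$, for instance a special Lagrangian of phase zero in a Calabi-Yau surface. For every $\epsilon>2\sqrt2/3$ there is a tubular neighborhood $U$ of $\Sigma$ with the following property. If an immersion $F_0:\Sigma\to U$ is homotopic in $U$ to the inclusion and satisfies $\cos\alpha\ge\epsilon$, then the solution of \eqref{mcf} exists for all time, consists of embeddings, and converges smoothly to a holomorphic curve.
\end{thmb}

The constant cannot be lowered, whatever $N$ and $\Sigma$ are.

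\begin{thmc}
Let $\Sigma\subset N$ be as in Theorem B and let $U$ be any tubular neighborhood of $\Sigma$.
\begin{enumerate}[\rm (a)]
\item For every $\epsilon<2\sqrt2/3$ there is an embedding $F_0:\Sigma\to U$, homotopic to the inclusion and with $\cos\alpha>\epsilon$, for which \eqref{mcf} develops a singularity in finite time.
\item If $N$ is Calabi-Yau and $\kappa=\re\Omega$, then for every $\epsilon<\sqrt3/2$ there is a Lagrangian immersion $F_0:\Sigma\to U$, homotopic to the inclusion and with $\cos\theta>\epsilon$, for which \eqref{mcf} develops a singularity in finite time.
\end{enumerate}
\end{thmc}

Taking for $\Sigma$ a flat torus, we see that Theorem A is sharp too. We do not determine the best constant within the smaller class of Lagrangian immersions. Our results place it between $\sqrt3/2$ and $2\sqrt2/3$, so the critical oscillation of $\theta$ lies between $2\arcsin(1/3)$ and $\pi/3$. We expect that it equals $\pi/3$.

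The main step is a statement about a single surface. If $\epsilon>2\sqrt2/3$, then the conformal parametrization of the torus is a quasisymmetric embedding with growth exponent at most $\sqrt2$, at every point and every scale. Since the angle bound is preserved, this property passes to all blow-up limits, and we show that it forces them to be planes. For comparison, the complex parabola and the translators of Joyce, Lee and Tsui \cite{jlt} have arbitrarily small angle but two sheets at infinity.

The parametrizations in question are quasiregular curves in the sense of Pankka \cite{pankka}. In contrast with planar quasiregular maps, these have no good degree theory, compare \cite{ivv}. We replace it by a Carleman estimate whose weight is constant on lemniscates. Its proof uses the Fourier argument of Laptev and Weidl \cite{lw} for magnetic Hardy inequalities. The singularities in Theorem C come from a degree argument. The value $\pi/3$ in (b) was suggested by the theorem of Saldanha and Z\"uhlke \cite{sz} on spherical curves with bounded geodesic curvature, although we do not use that theorem.

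\section{Basic notations}

On $\C^2$ we use coordinates $(z,w)$ with $\kappa=\frac i2(dz\wedge d\bar z+dw\wedge d\bar w)$. An oriented plane in $\C^2$ is a complex line for exactly one orthogonal complex structure that induces the standard orientation. These structures form a sphere, so an oriented surface carries a map $J:M\to S^2$. Under \eqref{mcf} in a flat space
\begin{equation}\label{eq angle}
\Bigl(\dt-\Delta\Bigr)\cos\alpha=|\nabla J|^2\cos\alpha.
\end{equation}
In a K\"ahler-Einstein surface with Einstein constant $c$ one has instead $(\dt-\Delta)\cos\alpha\ge c\sin^2\alpha\cos\alpha$ on symplectic surfaces. See \cite{chenli,wang} for both facts.

We write $\zeta=\xi+i\eta$ for a conformal coordinate, $\partial$ and $\dbar$ for the derivatives with respect to $\zeta$ and $\bar\zeta$, and $B(p,R)$ for a disc in the $\zeta$-plane. Put $B_R=B(0,R)$ and
$$E(p,R)=\int_{B(p,R)}|\nabla F|^2\,d\xi\,d\eta.$$
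Every map into $\C^2$ satisfies
$$|\partial F|^2+|\dbar F|^2=\tfrac12|\nabla F|^2,\qquad |\partial F|^2-|\dbar F|^2=\kappa(F_\xi,F_\eta).$$
If $F$ is a conformal immersion, then $F_\eta=JF_\xi$ and the first expression is the area density. Hence $\cos\alpha\ge\epsilon$ implies
\begin{equation}\label{eq qr}
|\dbar F|\le k\,|\partial F|,\qquad k=\sqrt{\frac{1-\epsilon}{1+\epsilon}}.
\end{equation}
For an arbitrary map, \eqref{eq qr} is equivalent to $\frac\epsilon2|\nabla F|^2\le\kappa(F_\xi,F_\eta)$. The critical value $\epsilon_0=2\sqrt2/3$ corresponds to
$$k_0=3-2\sqrt2,\qquad \frac{1+k_0}{1-k_0}=\sqrt2.$$

We recall the standard consequences of \eqref{eq qr} for $k<1$. Since $F^*\kappa$ is exact, an integration by parts gives the Caccioppoli inequality
\begin{equation}\label{eq cacc}
\int\chi^2|\nabla F|^2\le C\int|\nabla\chi|^2|F-c|^2
\end{equation}
for all cut-off functions $\chi$ and all $c\in\C^2$. By Gehring's lemma \cite[Chapter V]{giaquinta} there is $m>2$ such that
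\begin{equation}\label{eq gehring}
\|\nabla F\|_{L^m(B(p,R))}\le CR^{2/m-1}E(p,2R)^{1/2}.
\end{equation}
With $\gamma=1-2/m$, Morrey's inequality then yields
\begin{equation}\label{eq holder}
\diam F(B(p,r))\le C\,(r/R)^\gamma E(p,2R)^{1/2}\qquad\text{for }r\le R.
\end{equation}
Here $m$ and $C$ depend only on $k$.

\section{Conformal parametrizations}

Fix two distinct points $p,q\in\C$ and set
$$P(\zeta)=(\zeta-p)(\zeta-q),\qquad \|f\|^2=\int_\C|f|^2\,|P|^{-\sqrt2}\,d\xi\,d\eta.$$
The weight is integrable, because $\sqrt2<2<2\sqrt2$. By scaling,
\begin{equation}\label{eq one}
\|1\|^2=C\,|p-q|^{2-2\sqrt2}.
\end{equation}

\begin{lemma}\label{lem carleman}
Let $G:\C\to\C^2$ be smooth with bounded gradient, and suppose $G(p)=G(q)=0$. Then
$$k_0\,\|\partial G\|\le\|\dbar G\|.$$
\end{lemma}

\begin{proof}
Cutting off $G$ at distance $r$ from $p$ and $q$, and at distance $R$ from the origin, changes $\nabla G$ by a term of squared norm $O(r^{2-\sqrt2}+R^{2-2\sqrt2})$. So we may assume that $G$ has compact support in $\C\setminus\{p,q\}$.

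Away from the zeros and the critical point of $P$, the function $s+i\sigma=\log P$ is a local conformal coordinate. The function $s$ and the closed form $d\sigma$ are smooth on all of $\C\setminus\{p,q\}$. Let $a=1/\sqrt2$, so that the weight is $e^{-2as}$. Write $G=e^{as}g$ and $D=-i\partial_\sigma$. The forms $|\partial G|^2d\xi\wedge d\eta$ and $|\dbar G|^2d\xi\wedge d\eta$ are conformally invariant. Therefore
\begin{align*}
4\|\dbar G\|^2&=\int|g_s+(a-D)g|^2\,ds\wedge d\sigma,\\
4\|\partial G\|^2&=\int|g_s+(a+D)g|^2\,ds\wedge d\sigma.
\end{align*}
When we expand the squares, the mixed terms are multiples of
$$2\langle g_s,g\rangle\,ds\wedge d\sigma=d(|g|^2d\sigma),\qquad \langle g_s,Dg\rangle\,ds\wedge d\sigma=g^*\kappa,$$
where $\langle\cdot,\cdot\rangle$ is the real inner product. Both forms have compactly supported primitives, so their integrals vanish. Hence $4(\|\dbar G\|^2-k_0^2\|\partial G\|^2)$ equals
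$$\int_\R\int_{\{|P|=e^s\}}\Bigl((1-k_0^2)|g_s|^2+|(a-D)g|^2-k_0^2|(a+D)g|^2\Bigr)d\sigma\,ds.$$

For all but one value of $s$, the level set $\{|P|=e^s\}$ consists either of two circles on which $\sigma$ has period $2\pi$, or of one circle on which it has period $4\pi$. In both cases the eigenvalues of $D$ lie in $\frac12\Z$. It remains to check that
$$|a-n|\ge k_0|a+n|\qquad\text{for all }n\in\tfrac12\Z.$$
This is clear for $n\le0$. For $n=\frac12$ and $n=1$ it is an equality. For $n\ge1$ the quotient $(n-a)/(n+a)$ is increasing.
\end{proof}

\begin{lemma}\label{lem twopoint}
Let $F:\C\to\C^2$ be smooth with bounded gradient, and suppose $\|\dbar F\|\le k\|\partial F\|$ for some $k<k_0$. Then there is $\Lambda=\Lambda(k)$ such that
\begin{equation}\label{eq twopoint}
E(p,R)\le\Lambda\Bigl(\frac{R}{|p-q|}\Bigr)^{2\sqrt2}|F(p)-F(q)|^2\qquad\text{for }R\ge|p-q|.
\end{equation}
\end{lemma}

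\begin{proof}
Put $b=(F(q)-F(p))/(q-p)\in\C^2$ and apply Lemma \ref{lem carleman} to $G=F-F(p)-(\zeta-p)b$. This gives
$$k_0\|\partial F-b\|\le\|\dbar F\|\le k\|\partial F\|.$$
Thus $(k_0-k)\|\partial F\|\le k_0|b|\,\|1\|$, and by \eqref{eq one}
$$\|\nabla F\|^2\le C(k)\,|p-q|^{-2\sqrt2}\,|F(p)-F(q)|^2.$$
On $B(p,R)$ we have $|P|\le2R^2$, and \eqref{eq twopoint} follows.
\end{proof}

Suppose that an immersion $F:\C\to\C^2$ satisfies \eqref{eq qr}, and satisfies \eqref{eq twopoint} for all $p\neq q$. Then $F$ is injective. Combining \eqref{eq twopoint} with \eqref{eq holder}, we obtain for $|\zeta-p|\ge|q-p|$
\begin{equation}\label{eq qs}
\frac1C\Bigl(\frac{|\zeta-p|}{|q-p|}\Bigr)^{\gamma}\le\frac{|F(\zeta)-F(p)|}{|F(q)-F(p)|}\le C\Bigl(\frac{|\zeta-p|}{|q-p|}\Bigr)^{\sqrt2}.
\end{equation}
Indeed, both inequalities follow by estimating $E(p,2|\zeta-p|)$ with \eqref{eq twopoint}, using the pair $p,\zeta$ for the first and the pair $p,q$ for the second. In particular $F$ is proper. If $p$ and $q$ realize the diameter of the preimage of a closed ball of radius $r$ in $\C^2$, then this preimage has area at most
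\begin{equation}\label{eq area}
\tfrac12E(p,|p-q|)\le2\Lambda r^2.
\end{equation}

We call a surface in $\C^2$ a \emph{$\Lambda$-plane} if $\cos\alpha\ge\epsilon_0$ and if it is the image of a conformal immersion $F:\C\to\C^2$ that satisfies \eqref{eq twopoint} for all $p\ne q$. This notion is invariant under translations and dilations.

An immersed torus in $\C^2/\Gamma$ lifts, by uniformization, to a conformal immersion of $\C$ with periodic gradient. Lemma \ref{lem twopoint} therefore has the following consequence.

\begin{lemma}\label{lem torus}
The lift of an immersed torus in $\C^2/\Gamma$ with $\cos\alpha\ge\epsilon>\epsilon_0$ is a $\Lambda$-plane, where $\Lambda$ depends only on $\epsilon$.
\end{lemma}

\begin{remark}\label{rem embedded}
Throughout, a torus $F:M\to\C^2/\Gamma$ is called embedded in Theorem A if its lift $\C\to\C^2$ is an embedding. Equivalently, $F$ is an embedding into the covering space $\C^2/F_*\pi_1(M)$, which is $N$ itself for a torus homotopic to the zero section of $T^*T^2$. In a smaller quotient, different translates of the lift may of course meet, as they do for a multiply covered flat torus. This has no influence on the flow, and the Hamiltonian isotopy in Remark 1.1 takes place in this covering space.
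\end{remark}

For Theorem B we need a local version of Lemma \ref{lem torus}. Fix a tubular neighborhood $U_0$ of $\Sigma$.

\begin{lemma}\label{lem local}
For $\epsilon>\epsilon_0$ there are $k'<k_0$ and $\Lambda$ with the following property. Let $F_j:\Sigma\to U_0$ be immersions homotopic to the inclusion, with $\cos\alpha\ge\epsilon$ and $\max\dist(F_j,\Sigma)\to0$, and let $p_j\in\Sigma$. After passing to a subsequence, the $F_j$ are embeddings, the points $F_j(p_j)$ converge, and there are conformal charts $\varphi_j:B_{10}\to\Sigma$ for the induced metrics, with $\varphi_j(0)=p_j$, such that:
\begin{enumerate}[\rm(i)]
\item in holomorphic coordinates on $N$ that are unitary at $\lim F_j(p_j)$, the maps $F_j\circ\varphi_j$ satisfy $|\dbar F|\le k'|\partial F|$, and they satisfy \eqref{eq twopoint} for $p,q\in B_1$ and $R\le8$;
\item the distance from $F_j(p_j)$ to $F_j(\Sigma\setminus\varphi_j(B_1))$ is bounded away from zero.
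\end{enumerate}
\end{lemma}

\begin{proof}
The areas of the $F_j$ are at most $\area(\Sigma)/\epsilon$, since $\kappa$ is closed.

\smallskip\noindent
\emph{Step 1. A simple closed curve whose image under $F_j$ has small length $\ell$ bounds a disc whose image has diameter at most $C\ell$.}

The image of the curve bounds a disc $\Delta$ in $U_0$ of area at most $C\ell^2$. Since $F_j$ is a homotopy equivalence, the curve bounds a disc $D$ in the domain. The sphere $F_j(D)-\Delta$ represents a multiple $n[\Sigma]$ in $H_2(U_0)$. If the genus is positive, then $\pi_2(U_0)=0$ and so $n=0$. If the genus is zero, there are two choices for $D$, and the two values of $n$ add up to $1$. Both are nonnegative for small $\ell$, because $F_j^*\kappa>0$. So again we can choose $D$ with $n=0$. Then
$$\epsilon\area(D)\le\int_DF_j^*\kappa=\int_\Delta\kappa\le C\ell^2.$$
Let $x\in F_j(D)$ and let $v(r)$ be the area of the part of $D$ that is mapped into the ball of radius $r$ about $x$. As long as this ball is small and misses $F_j(\partial D)$, the theorem of Stokes, the isoperimetric inequality and the coarea formula give $v\le C(v')^2$. Hence $v(r)\ge r^2/C$. So $x$ has distance at most $C\ell$ from $F_j(\partial D)$.

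\smallskip\noindent
\emph{Step 2. After reparametrization, a subsequence converges uniformly to a $K$-quasiconformal homeomorphism $F_\infty$ onto $\Sigma$, where $K=\frac{1+k}{1-k}<\sqrt2$.}

The induced conformal structures stay in a compact subset of moduli space. Otherwise there would be noncontractible annuli of unbounded modulus. By the area bound these would contain noncontractible curves of arbitrarily small length, contradicting Step 1. So we may assume that the conformal structures converge smoothly. In genus zero we normalize by M\"obius transformations, so that the images of three fixed points stay a definite distance apart.

By the Courant-Lebesgue lemma, each disc of small radius $\delta$ lies in a concentric disc of radius at most $\sqrt\delta$ whose boundary has an image of length $O(|\log\delta|^{-1/2})$. This disc is the one provided by Step 1. In genus zero this follows from the normalization. Thus the $F_j$ are equicontinuous, and a subsequence converges uniformly and weakly in $W^{1,2}$ to a map $F_\infty$ of degree one onto $\Sigma$. The energy is lower semicontinuous and $F_j^*\kappa\to F_\infty^*\kappa$ as distributions. So $F_\infty$ satisfies $\frac\epsilon2|\nabla F|^2\le\kappa(F_\xi,F_\eta)$, that is, it is $K$-quasiregular. By the Sto\"\i low factorization \cite{aim} it is a homeomorphism.

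\smallskip\noindent
\emph{Step 3. The local estimate.}

We may assume that $p_j$ converges. Fix $k<k'<k''<k_0$ and a large number $L\ge10$, to be chosen in terms of $\epsilon$. Take convergent conformal charts $\varphi_j:B_{4L}\to\Sigma$ with $\varphi_j(0)=p_j$, and write $F$ for $F_j\circ\varphi_j$ in the given coordinates on $N$. If the charts are small enough, then $|\dbar F|\le k'|\partial F|$ holds in the Euclidean norm for large $j$.

For a $K$-quasiconformal map, the diameters of the images of two small concentric discs, whose radii have ratio $4L$, have ratio at most $C(K)L^K$. This follows from local quasisymmetry and the $K$-quasi-invariance of the modulus \cite{aim}. After a dilation of $\C^2$ we therefore have, for large $j$,
$$\diam F(B_1)=1,\qquad \diam F(B_{4L})\le CL^K.$$
By \eqref{eq holder} and \eqref{eq cacc} this implies $E(0,2)\ge1/C$ and $E(0,2L)\le CL^{2K}$.

Let $\chi$ be a standard cut-off function that equals $1$ on $B_L$ and is supported in $B_{2L}$. Set $\tilde F=\chi\,(F-F(0))$. For $p,q\in B_1$ the weight $|P|^{-\sqrt2}$ is bounded below on $B_2$, and it is at most $CL^{-2\sqrt2}$ outside $B_L$. Hence
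$$\|\partial\tilde F\|\ge\frac1C,\qquad \|\dbar\tilde F\|\le k'\|\partial\tilde F\|+CL^{K-\sqrt2},$$
where $C$ depends only on $\epsilon$. Since $K<\sqrt2$, we can fix $L$ so that $\|\dbar\tilde F\|\le k''\|\partial\tilde F\|$. Now Lemma \ref{lem twopoint} gives (i).

Property (ii) holds because $F_\infty$ is injective. Finally, if infinitely many $F_j$ had a double point, we could apply (i) and (ii) with $p_j$ replaced by one of its preimages. By (ii) the other preimage would lie in $\varphi_j(B_1)$, and this contradicts (i).
\end{proof}

\section{Ancient solutions}

We now show that the estimate of the previous section leaves no room for a singularity model.

\begin{lemma}\label{lem liouville}
Let $M_t\subset\C^2$, $t\le0$, be a smooth solution of the mean curvature flow with bounded second fundamental form. If there is $\Lambda$ such that every $M_t$ is a $\Lambda$-plane, then $M_t$ is a static flat plane.
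\end{lemma}

\begin{proof}
We may assume $0\in M_0$. Let $\rho=(4\pi|t|)^{-1}e^{-|x|^2/4|t|}$. By \eqref{eq area}, the integral $\Theta(t)=\int_{M_t}\rho\,d\mu$ is bounded and Huisken's monotonicity formula \cite{huisken} applies. So $\Theta$ is nonincreasing, with limit $1$ as $t\to0$. From \eqref{eq angle} we get $(\dt-\Delta)\frac1{\cos\alpha}\le-|\nabla J|^2$. As in \cite{chenli,wang}, it follows that
$$\dt\int_{M_t}\frac{\rho}{\cos\alpha}\,d\mu\le-\int_{M_t}|\nabla J|^2\rho\,d\mu.$$
Hence there are times $t_j\to-\infty$ such that the surfaces $S_j=|t_j|^{-1/2}M_{t_j}$ satisfy
\begin{equation}\label{eq small}
\int_{S_j}|\nabla J|^2e^{-|x|^2/4}\,d\mu\to0.
\end{equation}

The $S_j$ stay at bounded distance from the origin, by \eqref{eq area} and $\Theta\ge1$. Choose their conformal parametrizations $F_j$ so that $F_j(0)$ is bounded and $|F_j(1)-F_j(0)|=1$. By \eqref{eq twopoint} and \eqref{eq gehring}, the $F_j$ are bounded in $W^{1,m}_{\rm loc}(\C)$. A subsequence converges locally uniformly to a nonconstant map $F$, and $|F(\zeta)|=O(|\zeta|^{\sqrt2})$ by \eqref{eq qs}.

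The Dirichlet integral is conformally invariant. So \eqref{eq small} and the Poincar\'e inequality in the $\zeta$-plane show that a subsequence of the maps $J_j$ converges in $L^2_{\rm loc}(\C)$ to a constant $J_\infty$. The $J_j$ are bounded and $m>2$, so
$$\partial_\eta F_j-J_\infty\partial_\xi F_j=(J_j-J_\infty)\,\partial_\xi F_j\to0\quad\text{in }L^2_{\rm loc}(\C).$$
Therefore $F$ is holomorphic for $J_\infty$, and $F_j\to F$ strongly in $W^{1,2}_{\rm loc}$ by the interior estimate for the Cauchy-Riemann operator. Because $\sqrt2<2$, the map $F$ is affine.

The $F_j$ are uniformly proper by \eqref{eq qs}. Together with \eqref{eq area} and the strong convergence, this shows that $\Theta(t_j)$ converges to the Gaussian area of a plane of multiplicity one, which is at most $1$. Thus $\Theta\equiv1$, and $M_t=\sqrt{-t}\,M_{-1}$ by the monotonicity formula. As the curvature stays bounded for $t\to0$, it vanishes identically.
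\end{proof}

\begin{lemma}\label{lem curvature}
Let $F_j$ be solutions of \eqref{mcf} on intervals $[0,T_j)$ with $\cos\alpha\ge\epsilon>\epsilon_0$. Assume one of the following.
\begin{enumerate}[\rm(a)]
\item Each $F_j$ is a torus in some $\C^2/\Gamma_j$.
\item $T_j\le1$, the maps $F_j(\cdot,t):\Sigma\to U_0$ are homotopic to the inclusion, and $\dist(F_j,\Sigma)\to0$ uniformly in space and time.
\end{enumerate}
Then there is a constant $C$ such that $t|A|^2\le C$ for all large $j$.
\end{lemma}

\begin{proof}
Otherwise a subsequence has points $(p_j,t_j)$ at which $t|A|^2$ attains its maximum over $t\le t_j$, and these maxima tend to infinity. In case (a) we pass to the lifts. Rescale parabolically about $(F_j(p_j,t_j),t_j)$ by the factor $|A|(p_j,t_j)$. In case (b) this factor tends to infinity. The rescaled flows satisfy $|A|^2\le2$ on time intervals that exhaust $(-\infty,0]$. A subsequence converges smoothly to a complete connected ancient solution $M_t$ in $\C^2$, with $|A|=1$ at a point of $M_0$.

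Fix $t\le0$. The image of $p_j$ at the rescaled time $t$ stays bounded. Parametrize the corresponding slice near $p_j$ as in Lemma \ref{lem torus} or Lemma \ref{lem local}. Then dilate the $\zeta$-plane so that the rescaled map satisfies $|F(1)-F(0)|=1$, with $\zeta=0$ corresponding to $p_j$. In case (b), inequality \eqref{eq qs} holds on $B_1$. Together with Lemma \ref{lem local}(ii), it shows that the dilated copies of $B_1$ exhaust $\C$ and that the rest of the surface moves off to infinity.

In both cases \eqref{eq qs} now implies that a subsequence of these parametrizations converges locally uniformly to a proper injective map from $\C$ onto $M_t$. They are conformal maps into smoothly convergent surfaces, so the convergence is smooth and the limit is a conformal immersion. Inequality \eqref{eq twopoint} passes to the limit. Thus each $M_t$ is a $\Lambda$-plane, with $\Lambda$ independent of $t$. This contradicts Lemma \ref{lem liouville}.
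\end{proof}

\noindent\textbf{Proof of Theorem A.}
Suppose first that $\epsilon>\epsilon_0$. By \eqref{eq angle} the inequality $\cos\alpha\ge\epsilon$ is preserved. Lemma \ref{lem torus} shows that all time slices are embedded, in the sense of Remark \ref{rem embedded}. Lemma \ref{lem curvature}(a), applied to arbitrary sequences of solutions, gives \eqref{eq curv}. So the flow exists for all time. By the interior estimates, $A$ and all its derivatives tend to zero as $t\to\infty$.

The area is nonincreasing and the curvature is bounded for $t\ge1$, so the intrinsic diameter of $M$ stays bounded. It follows that for large $t$ all tangent planes of the lifted surface are within $o(1)$ of a single plane. The lift is then an entire graph of slope $o(1)$ over that plane. It is also invariant under the lattice $F_*\pi_1(M)$, which has rank two and does not depend on $t$. Hence it is the graph of a periodic function $u$ over the span of this lattice. The function $u$ solves $u_t=g^{ij}(Du)\,u_{ij}$, and $Du\to0$ with all derivatives. Integrating over a period, we find for large $t$
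$$\dt\int|Du|^2=-2\int\langle\Delta u,g^{ij}u_{ij}\rangle\le-\int|D^2u|^2\le-c\int|Du|^2.$$
By interpolation, all derivatives of $u$ decay exponentially. So $u$ converges smoothly to a constant.

If $\epsilon=\epsilon_0$, we apply the strong maximum principle to \eqref{eq angle}. Either $\min\cos\alpha>\epsilon_0$ for all small $t>0$, and the first case applies, or $J$ is constant. In the second case the lift is holomorphic for $J$ and has a periodic derivative. It is therefore affine, and the flow is static.
\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem B.}
It suffices to prove the conclusion for large $j$ along any sequence of admissible initial immersions $F_j(\cdot,0)$ that lie in tubular neighborhoods shrinking to $\Sigma$.

Fix $\epsilon'\in(\epsilon_0,\epsilon)$. By the evolution inequality for the K\"ahler angle there is $t_0\in(0,1)$ such that $\cos\alpha\ge\epsilon'$ for $t\le t_0$, as long as the flow exists. Let $d$ denote the distance to $\Sigma$. Near $\Sigma$ the Hessian of $d^2$ has two eigenvalues close to $2$. Because $\Sigma$ is minimal, the sum of the other two is $O(d^2)$. So the trace of this Hessian over any plane is at least $-Cd^2$, and
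$$\Bigl(\dt-\Delta\Bigr)d^2\le Cd^2.$$
Hence $\dist(F_j,\Sigma)\to0$ uniformly for $t\le t_0$.

By Lemma \ref{lem curvature}(b), the flows exist on $[0,t_0]$ for large $j$ and satisfy $t|A|^2\le C$. By Lemma \ref{lem local} they consist of embeddings. At time $t_0$ they have uniformly bounded area and uniformly bounded curvature with all derivatives. So they subconverge smoothly to a covering of $\Sigma$, which has degree one. Thus $F_j(\Sigma,t_0)$ is a normal graph over $\Sigma$ that tends to zero in $C^\infty$.

The metric of $N$ is real analytic and $\Sigma$ minimizes area in its homology class. We can therefore use the following consequence of the \L ojasiewicz-Simon inequality \cite{simon}. The flow of a sufficiently small normal graph over a closed local minimizer of area exists for all time, remains a small graph, and converges smoothly to a minimal surface of the same area. In our case the limit is homologous to $\Sigma$ and has the same area, so it is calibrated by $\kappa$.
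\hfill$\square$

\section{Singular solutions}

Choose coordinates $(z,w)$ about a point of $\Sigma$ in which $\Sigma=\{z=0\}$ and in which the metric and $\kappa$ are standard at the origin. Let $F:\C\to\C^2$ be a map with $F(\zeta)=(0,\zeta)$ for large $|\zeta|$. For small $\varrho>0$ we can replace a small disc of $\Sigma$ by $\varrho F$. This gives a map $\Sigma\to N$ that is homotopic to the inclusion and lies in an $O(\varrho)$-neighborhood of $\Sigma$. We call it the \emph{insertion} of $F$ at scale $\varrho$.

\begin{lemma}\label{lem degree}
Let $F_a:\C\to\C^2$ be a smooth family of maps, where $a\in\C$ and $|a|\le1$. Suppose that, for some $\delta>0$ and uniformly in $a$,
$$F_a(\zeta)=(\zeta^2,\delta a\zeta)\ \text{ near }\zeta=0,\qquad F_a(\zeta)=(0,\zeta)\ \text{ near }\zeta=\infty,$$
and that each $F_a$ is an immersion on $\C\setminus\{0\}$. Then for every sufficiently small $\varrho$ there is an $a$ with $|a|=1$ such that the flow of the insertion of $F_a$ at scale $\varrho$ becomes singular by the time $\varrho$.
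\end{lemma}

\begin{proof}
Suppose that, for a sequence $\varrho\to0$, all the flows with $|a|=1$ are smooth on $[0,\varrho]$. Dilate them parabolically by the factor $\varrho^{-1/2}$. The initial surfaces then have bounded area ratios. They converge to the plane $\{z=0\}$ as measures, and smoothly away from the origin. By the monotonicity formula and White's regularity theorem \cite{white}, the flows converge smoothly to the static plane for $0<t\le1$. By pseudolocality \cite{chenyin}, the convergence extends to $t=0$ away from the origin. All of this is uniform in $a$.

Fix a small $\varrho$ from the sequence and let $X=\{|\zeta|\le\varrho^{-1/2}\}$. The image of $\partial X$ stays close to the unit circle of $\{z=0\}$. By the maximum principle for $|x|^2$, the image of $X$ stays in a bounded region. Let $Y$ be the disc obtained by attaching the cylinder $\{|a|=1\}\times[0,1]$ to $\{|a|\le1\}$ along $t=0$. The maps $F_a$ and their flows define a continuous map
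$$V=\partial_\xi F:X\times Y\to\R^4.$$
It vanishes only at $\zeta=a=0$. There it is a multiple of $(2\zeta,\delta a)$, so this zero is nondegenerate. Consequently $V/|V|$ has degree $\pm1$ on the sphere $\partial(X\times Y)$.

On this sphere, however, either $\zeta\in\partial X$ or $t=1$. So $V$ lies in a plane close to $\{z=0\}$, and $V/|V|$ omits the direction $(1,0)$. Its degree is therefore zero, which is a contradiction.
\end{proof}

To apply the lemma we must join a doubly covered plane near $\zeta=0$ to a simple plane near $\zeta=\infty$, with control on the angle. We do this through a slowly varying family of cones. Write $\zeta=re^{i\sigma}$.

\medskip
\noindent\textbf{Proof of Theorem C(a).}
We may assume $\epsilon>0$. For $\tau\in[0,\pi/2]$ consider the curve
$$\gamma_\tau(\sigma)=(e^{2i\sigma}\cos\tau,\ e^{i\sigma}\sin\tau)$$
in $S^3$. The cone over it has constant K\"ahler angle, with
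$$\cos\alpha=\frac{\langle i\gamma_\tau,\gamma_\tau'\rangle}{|\gamma_\tau'|}=\frac{1+\cos^2\tau}{\sqrt{1+3\cos^2\tau}}\ \ge\ \frac{2\sqrt2}3.$$
Equality holds for $\cos^2\tau=1/3$. If $\tau=\tau(s)$ varies slowly enough, the tangent planes of the cylinder $e^s\gamma_{\tau(s)}(\sigma)$ are so close to those of the cones that $\cos\alpha>\epsilon$. Let $\tau$ increase from $\arctan\delta$ to $\pi/2$, where $\delta>0$ is small. Then the cylinder is embedded, because $\sin\tau>0$. After reparametrizing $s$ by $r$, it is a map of $\{r\ge2\}$ that equals $(\zeta^2,\delta r^2e^{i\sigma})$ near $r=2$ and $(0,\zeta)$ for large $r$.

We extend this map to $r\le2$ by
$$F_a=\bigl(\zeta^2,\ \delta\,b_a(r)e^{i\sigma}\bigr),\qquad b_a=h\cdot\bigl((1-f)a+f+i\psi\bigr).$$
The real functions $h,f,\psi$ of $r$ are chosen as follows. The function $h$ is positive for $r>0$, equals $r$ near $0$, and equals $r^2$ near $2$. The function $f$ is nondecreasing, equals $0$ near $0$ and $1$ near $2$, and satisfies $f(1)=\frac12$ and $f'(1)>0$. The function $\psi$ is supported near $1$, is small in $C^1$, and satisfies $\psi(1)=\psi'(1)=0\ne\psi''(1)$.

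Near $\zeta=0$ the maps $F_a$ are holomorphic. On the rest of $\{r\le2\}$ they are two-valued graphs of slope $O(\delta)$. So for small $\delta$ they satisfy $\cos\alpha>\epsilon$, and they satisfy the hypotheses of Lemma \ref{lem degree}. This already gives singular flows starting from immersions.

It remains to obtain an embedding. For small $\delta$ the only double points of $F_a$ are the pairs $\pm\zeta$ with $b_a(r)=0$. If $|a|=1$, then $b_a(r)=0$ with $r>0$ implies $2f-1+\psi^2=0$. This forces $r=1$ and $a=-1$. So $F_a$ is an embedding for all other $a$ on the unit circle.

We claim that the flow of $F_{-1}$ in $\C^2$ is embedded for small $t>0$. By uniqueness, it is invariant under $(z,w)\mapsto(e^{2i\sigma}z,e^{i\sigma}w)$. Near the circle of double points it is thus a two-valued graph $w=c(|z|,t)e^{i\sigma}$ over $z=|z|e^{2i\sigma}$, and $w_t=g^{ij}w_{ij}$. At $(|z|,t)=(1,0)$ we have $c=0$, the derivative $c'$ is real and nonzero, and $\im c''\neq0$. The angular derivative of $w$ vanishes there, so the induced metric is diagonal in polar coordinates. It follows that
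$$\im c_t=\frac{\im c''}{1+|c'|^2}\neq0.$$
Hence $c$ is a local diffeomorphism from the $(|z|,t)$-plane to $\C$ near $(1,0)$, and it has no zeros nearby with $t>0$. This proves the claim.

Fix such a time $t_1>0$. By continuous dependence and pseudolocality, there is an open arc about $a=-1$ on which, for all small $\varrho$, the flow of the insertion exists up to the time $\varrho^2t_1$ and is embedded at that time. At that time it still lies in $U$ and satisfies $\cos\alpha>\epsilon$. Outside the arc the insertion itself is embedded. So the singular flow given by Lemma \ref{lem degree} has an embedded time slice with the required properties, and we take this slice as $F_0$.
\hfill$\square$

\medskip
For part (b) we need Lagrangian cones. In our coordinates the flat Calabi-Yau structure is
$$\omega=\re(dz\wedge dw),\qquad\Omega=\kappa-i\im(dz\wedge dw),$$
with complex structure $I(z,w)=(-\bar w,\bar z)$. The form $\lambda=\langle Ix,dx\rangle$ satisfies $d\lambda=2\omega$.

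Let $\gamma_\tau:S^1\to S^3$ be a smooth compact family of immersions with $\gamma_\tau^*\lambda=0$, so that the cones over them are Lagrangian. As in \cite{eg}, such a family gives rise to a Lagrangian cylinder. For a function $\tau(s)$ we set
\begin{equation}\label{eq trace}
F(s,\sigma)=e^s\,e^{\phi I}\gamma_{\tau(s)}(\sigma),\qquad \phi=\tfrac12\,\tau'(s)\,\langle I\gamma,\partial_\tau\gamma\rangle.
\end{equation}
Then $F^*\lambda=e^{2s}(d\phi+2\phi\,ds)=d(e^{2s}\phi)$, so $F$ is Lagrangian. It is conical where $\tau$ is constant. If $\tau'$ and $\tau''$ are small, it is an immersion whose tangent planes are close to those of the cones.

\begin{lemma}\label{lem hexagon}
For every $\eta>0$ there is such a family $\gamma_\tau$, $0\le\tau\le1$, with $\gamma_0=(e^{2i\sigma},0)$ and $\gamma_1=(0,e^{i\sigma})$, for which all cones satisfy $|\theta|<\pi/6+\eta$.
\end{lemma}

\begin{proof}
Let $\theta(u)$ be a smooth function, and let $X=(z,\bar w)$ be a unit length solution of
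$$X'=i\begin{pmatrix}\cos\theta&\sin\theta\\ \sin\theta&-\cos\theta\end{pmatrix}X.$$
Then $\gamma=(z,w)$ is a unit speed curve in $S^3$ with $zw'-wz'=-i\sin\theta$ and $\kappa(\gamma,\gamma')=\cos\theta$. So the cone over $\gamma$ is Lagrangian with phase $\theta$.

We take $\theta(u)=\beta\,g(u/\ell)$, where $|g|\le1$ and $g(u+1)=-g(u)$. Let $T=T(\ell,\beta)\in SU(2)$ be the fundamental matrix over $[0,\ell]$, and let $S=\operatorname{diag}(1,-1)$. Conjugation by $S$ changes the sign of $\theta$. Hence, if $X(0)$ is an eigenvector of $ST$ with eigenvalue $e^{2\pi i/3}$, then
$$X(u+\ell)=e^{2\pi i/3}SX(u)$$
for all $u$, and $\gamma$ closes up with period $6\ell$. The matrix $ST$ has determinant $-1$ and trace $2i\im T_{11}$. So it has the simple eigenvalues $e^{\pi i/3}$ and $e^{2\pi i/3}$ exactly when
\begin{equation}\label{eq closing}
\im T_{11}(\ell,\beta)=\frac{\sqrt3}2.
\end{equation}

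For the step function with $g=1$ on $(0,1)$ we have $\im T_{11}=\sin\ell\cos\beta$. In the rectangle $[0,\pi]\times[0,\pi/2]$, equation \eqref{eq closing} then defines a regular arc from $(2\pi/3,0)$ to $(\pi/3,0)$. This arc is transverse to $\{\beta=0\}$ and lies in $\{\beta\le\pi/6\}$.

If a smooth $g$ is $L^1$-close to the step function, then $\im T_{11}$ is $C^1$-close to $\sin\ell\cos\beta$, and it still equals $\sin\ell$ for $\beta=0$. So the arc persists, with the same end points and with $\beta<\pi/6+\eta$. Along it we choose unit eigenvectors smoothly, and we parametrize the resulting curves by $\sigma=\pi u/(3\ell)$. For $\beta=0$ we have $ST=\operatorname{diag}(e^{i\ell},-e^{-i\ell})$. We may therefore take the eigenvector $(1,0)$ at $\ell=2\pi/3$ and $(0,1)$ at $\ell=\pi/3$. These give the required curves $\gamma_0$ and $\gamma_1$.
\end{proof}

\noindent\textbf{Proof of Theorem C(b).}
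Choose $\eta>0$ small with $\cos(\pi/6+\eta)>\epsilon$. Apply \eqref{eq trace} to the family of Lemma \ref{lem hexagon}, with $\tau$ increasing slowly from $0$ to $1$. After reparametrizing $s$ by $r$, we obtain a Lagrangian map $\C\to\C^2$ that equals $(\zeta^2,0)$ for $r\le2$ and $(0,\zeta)$ for large $r$. Away from $\zeta=0$ it is an immersion with $|\theta|<\pi/6+\eta$.

Let $\chi(|z|)$ be a cut-off function that equals $1$ near $0$ and is supported in $\{|z|<1\}$. For $r\le2$ we replace the map by
$$F_a=\bigl(\zeta^2,\ 2\partial_zv_a\bigr),\qquad v_a=\tfrac23\,\delta\,\chi\,\re(a\zeta^3),\qquad z=\zeta^2.$$
Then $\re(w\,dz)=dv_a$, so $F_a$ is Lagrangian. It equals $(\zeta^2,\delta a\zeta)$ near $\zeta=0$, and its phase on $\{r\le2\}$ is $O(\delta)$. For small $\delta$ we thus have $|\theta|<\pi/6+\eta$, and Lemma \ref{lem degree} applies.

We use Darboux coordinates in which $\Sigma=\{z=0\}$ and the Calabi-Yau structure is standard at the origin. Then the insertions of $F_a$ are Lagrangian, and their phases differ from those of $F_a$ by $O(\varrho)$. For small $\varrho$ they lie in $U$ and satisfy $\cos\theta>\epsilon$. By Lemma \ref{lem degree}, one of the immersions with $|a|=1$ becomes singular in finite time.
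\hfill$\square$

\end{document}
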